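\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\newcommand{\del}{\partial\!\Orb}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
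\newcommand{\bY}{\mathbb Y}
\newcommand{\bU}{\mathbb U}
\newcommand{\bL}{\mathbb L}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sF}{\mathsf F}
\newcommand{\sI}{\mathsf I}
\newcommand{\sK}{\mathsf K}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\rs}{\mathrm{rs}}

\begin{document}

\title{Arithmetic transfer at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of arithmetic transfer for $U(n)\times U(n+1)$ over an unramified quadratic extension of $p$-adic fields, $p$ odd, in every rank and for every test function. In particular, we obtain arithmetic transfer identities on regular models for all parahoric levels.
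\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be odd, let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, and let $n\geq 1$. The trace formula approach to higher-dimensional Gross--Zagier formulas rests on local identities between intersection numbers on Rapoport--Zink (RZ) spaces and derivatives of orbital integrals. Such an identity is called an arithmetic fundamental lemma (AFL) in the case of good reduction, and an arithmetic transfer (AT) identity otherwise. Global applications need both.

In the linear setting of \cite{Li,LM}, Hultberg and Mihatsch \cite{HM} deduce AT for quaternion algebras from the linear AFL. In the unitary setting of \cite{Z12}, the AFL is a theorem \cite{Z21,MZ,ZZ}. AT conjectures were formulated there in \cite{RSZ1,RSZ2,ZZ,LRZ,LuoRZ}. For unramified $F/F_0$ and general $n$, the main results are those of Z.~Zhang \cite{ZZ} for compatible pairs of maximal parahoric levels, and those of Li--Rapoport--Zhang \cite{LRZ} on the quasi-canonical AFL and the graph version of their conjectures.

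Each of these results treats a particular level by means of an explicit test function. In contrast, W.~Zhang's smooth transfer theorem \cite{Z14} applies to all test functions. Even the formulation of an arithmetic counterpart has been hindered by the lack of regular models at deep level, see \cite[\S4]{Zsurvey}. In this article, we formulate and prove such a counterpart in the unitary setting. We first state the results informally.

\begin{thmA}[All test functions, see Theorem \ref{thm:A}]
Let $f$ be any Schwartz function on the unitary Lie algebra in $n+1$ variables. There exists a Jacquet--Rallis transfer $f'$ of $(f,0)$ such that, for all matching regular semi-simple $w'$ and $w$,
$$\del(w',f')=-\Int_f(w)\log(q).$$
\end{thmA}

Here, $\Int_f(w)$ is an intersection number on a moduli space of extensions of $p$-divisible groups. This space is formally smooth over the RZ space, so no regular model is needed. The definition involves a choice. Theorem A holds for every choice, and two choices differ by an orbital integral.

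\begin{thmB}[Regular models, see Theorem \ref{thm:B}]
Let $\cX$ be a regular model of finite level for a member of the RZ tower of $U(n)\times U(n+1)$. Let $\Delta_1,\Delta_2\subset\cX$ be Hecke translates of the diagonal cycle, and let $f$ be the corresponding test function. There exists a transfer $f'$ of $(f,0)$ such that, for all matching regular semi-simple $\gamma$ and $g$,
$$\del(\gamma,f')=-\langle g\Delta_1,\Delta_2\rangle_{\cX}\log(q).$$
\end{thmB}

Being of finite level means that $\cX$ is defined in terms of a truncation of the universal $p$-divisible group (Definition \ref{def:model}).

\begin{cor*}[see Corollary \ref{cor:parahoric}]
Arithmetic transfer holds for every pair of parahoric levels.
\end{cor*}

This includes the Iwahori level. It also covers, in inhomogeneous form, the existence statements (part (i)) of the conjectures of types $(r,0)$ and $(0,r)$ in \cite{LRZ}. Our functions $f'$ are not explicit, and we do not show that every transfer works after adding a correction term. We treat neither ramified $F/F_0$ nor the linear setting.

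The proof is local and does not use the AFL. We first show that vertical cycles only contribute orbital integrals. Next, we prove that AT is preserved by a partial Fourier transform. The new input here is a Poisson formula for the values of Kudla--Rapoport divisors at CM points with arbitrary endomorphism order. An induction on $n$ and an uncertainty principle complete the argument.

The overall strategy is modeled on \cite{Z14} and on the use of the Weil representation in \cite{BP,LZ,Z21}. We rely on Aizenbud's theorem \cite{Aiz} and on the local modularity theorem of Li--Zhang \cite{LZ}. The automorphisms $\nu_t$ in \S\ref{s:AT} come from \cite{AGRS}. Our computation at CM points is inspired by \cite{Gross,Li}.

\section{Statement of Results}

We fix the setting (\S\ref{ss:setting}) and recall the orbital integrals (\S\ref{ss:orb}) and moduli spaces (\S\ref{ss:moduli}). Then we define the intersection numbers (\S\ref{ss:int}) and state the results (\S\ref{ss:results}).

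\subsection{Setting and notation}\label{ss:setting}
Let $\varpi$ be a uniformizer of $F_0$, let $q$ be its residue cardinality, and put $\eta(x)=(-1)^{\ord(x)}$. Fix an unramified additive character $\psi$ of $F_0$ and a unit $\delta\in O_F$ of trace zero. Let $\breve F\supset F$ be the completed maximal unramified extension, with integers $\breve O$ and residue field $\bF$. Let $C$ be its completed algebraic closure, with valuation $v(\varpi)=1$.

For a hermitian space $U$, let $\Herm(U)$ be its space of self-adjoint endomorphisms. Put $Q(u)=\langle u,u\rangle$ and $uu^*=\langle\,\cdot\,,u\rangle u$. We denote by $\sF$ the Fourier transform on $U$ for $\psi(\mathrm{tr}_{F/F_0}\langle\ ,\ \rangle)$ and the self-dual measure. Spaces of Schwartz functions are denoted by $\cS$.

Let $V$ and $\bV$ be the two hermitian spaces of dimension $n$, in either order. Put $V^\sharp=V\oplus Fe$ and $\bV^\sharp=\bV\oplus Fe$, where $Q(e)\in F_0^\times$ is arbitrary. Set
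\begin{gather*}
G=U(V),\quad G^\sharp=U(V^\sharp),\quad J=U(\bV),\quad J^\sharp=U(\bV^\sharp),\quad H=GL_n(F_0),\\
W=\Herm(V^\sharp),\quad \bW=\Herm(\bV^\sharp),\quad W'=M_{n+1}(F_0),
\end{gather*}
and $S=\{\gamma\in GL_{n+1}(F)\mid\gamma\bar\gamma=1\}$. We write elements of $W$ as $w=(A,u,d)$, where $A\in\Herm(V)$ is the upper left block and $we=u+de$. The same applies to $\bW$. Haar measures are fixed arbitrarily.

\subsection{Orbital integrals}\label{ss:orb}
The groups $G$, $J$ and $H$ act by conjugation. An element $w$ of $W$, $\bW$, $G^\sharp$ or $J^\sharp$ is regular semi-simple if $e,we,\dots,w^ne$ is a basis. An element $w'$ of $W'$ or $S$ is regular semi-simple if the last standard column vector $e'$ and its transpose are both cyclic. Two such elements match if they have the same characteristic polynomial and $(w'^i)_{n+1,n+1}=\langle w^ie,e\rangle/Q(e)$ for all $i\geq0$. This identifies the regular semi-simple orbits of $W'$ with those of $W\sqcup\bW$, and those of $S$ with those of $G^\sharp\sqcup J^\sharp$. Define
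$$\Orb(w',f',s)=(-1)^{\ord\det(e',w'e',\dots,w'^ne')}\int_H f'(h^{-1}w'h)\,\eta(\det h)|\det h|^s\,dh,$$
and let $\del(w',f')$ be its derivative at $s=0$. On the unitary side, put $\Orb(w,f)=\int_Gf(g^{-1}wg)\,dg$, and similarly for $J$.

We call $f'$ a transfer of $(f,\phi)\in\cS(W)\times\cS(\bW)$ if $\Orb(w',f',0)$ equals $\Orb(w,f)$, resp.\ $\Orb(w,\phi)$, for all matching elements. The definition for groups is the same. Every pair has a transfer \cite{Z14}. If $f'\in\cS(W')$ is a transfer of $(f,0)$, we obtain a well-defined function on $\bW_\rs$ by
$$\Der_{f'}(w)=-\del(w',f')/\log(q),\qquad w'\text{ matching }w.$$
For two functions on $\bW_\rs$, we write $I_1\equiv I_2$ if $I_1-I_2=\Orb(\,\cdot\,,\phi)$ for some $\phi\in\cS(\bW)$.

\begin{lem}\label{lem:absorb}
If $I\equiv0$, then $I=\Der_{f'}$ for a transfer $f'$ of $(0,0)$.
\end{lem}
\begin{proof}
Let $\phi'$ be a transfer of $(0,\phi)$. Adding to $\phi'$ its translate by an element of $H$ with determinant $\varpi$ multiplies its orbital integrals by $1-q^{\pm s}$.
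\end{proof}

\subsection{Moduli spaces}\label{ss:moduli}
By an \emph{$O_F$-module} we mean a strict $\varpi$-divisible $O_{F_0}$-module with $O_F$-action. We use relative Dieudonn\'e theory, Grothendieck--Messing theory and duality \cite{ACZ,Fal}. We write $Y^\vee$ for the dual with conjugated action. The Lie algebra and the Hodge filtration split into eigenspaces $\Lie_i$ and $\Fil_i$, where $i=0$ is the structure embedding and $i=1$ its conjugate. The signature is the pair of ranks of $\Lie_0$ and $\Lie_1$. A quasi-homomorphism over a formal scheme is called \emph{bounded} if a fixed power of $\varpi$ turns it into a homomorphism.

Let $E/\breve O$ be the principally polarized $O_F$-module of signature $(0,1)$. Let $\bY/\bF$ be isoclinic of signature $(1,n-1)$, with a quasi-polarization $\lambda$ such that $\Hom^0_F(E,\bY)=\bV$. Put $\bY^\sharp=\bY\times E$, quasi-polarized so as to give $\bV^\sharp$. For $c\geq0$, let $\cN_c$ be the formal scheme \cite{RZ} of $O_F$-modules $Y$ of signature $(1,n-1)$ with a framing by $\bY$, such that $\varpi^c\lambda$ and $\varpi^c\lambda^{-1}$ lift to homomorphisms. Define $\cN^\sharp_c$ in the same way from $\bY^\sharp$. Let
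$$\cM_c\subset\cN_c^\sharp$$
be the locus where $\varpi^ce:E\to Y$ is a homomorphism. We enlarge $c$ whenever convenient. The following facts are standard.

First, the generic fibers of $\cN_c$ and $\cM_c$ are \'etale over $\bP^{n-1}$ via the period map. For $Y\in\cN_c(O_C)$, the Tate lattice $\Hom_{O_F}(TE,TY)$ is isometric to a lattice in $V$. For $Y\in\cM_c(O_C)$, it is isometric to a lattice in $V^\sharp$, compatibly with $e$. In both cases, the identification is unique up to $G$.

Second, the Dieudonn\'e module of an $\bF$-point has bounded distance from a lattice in $\bV$, resp.\ $\bV^\sharp$, of bounded discriminant \cite[Proposition 2.17]{RZ}. Hence the irreducible components of any $J$-stable closed subset of the reduced locus are projective, have compact open stabilizers, and form finitely many $J$-orbits.

Third, by a \emph{point} of a formal scheme we mean a point of the spectrum of one of its complete local rings. Dimensions are Krull dimensions. A point of $\cN_c$ or $\cM_c$ of characteristic $p$ is called \emph{basic} if $Y$ is isoclinic there. The basic points are those of the reduced locus, because an isoclinic group over $\bF[\![t]\!]$ is isogenous to a constant one \cite{Katz}.

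\subsection{Intersection numbers}\label{ss:int}
\subsubsection{The case of a test function}
Let $Y_1,Y_2$ be framed $O_F$-modules over some base. Let $\Ext(Y_1,Y_2)$ be the functor of extensions of $O_F$-modules
$$0\longrightarrow Y_2\longrightarrow X\longrightarrow Y_1\longrightarrow0$$
together with a splitting $s:Y_1\to X$ in the isogeny category. It is a commutative group functor, biadditive in $Y_1$ and $Y_2$. It is represented by a locally closed formal subscheme of the product of the base with the RZ space for $X$. By Grothendieck--Messing theory, it is formally smooth over the base, with Lie algebra $\Hom_{O_F}(\Fil Y_1,\Lie Y_2)$.

A quasi-homomorphism $w:Y_1\to Y_2$ defines a section $\sigma_w$, namely $X=Y_2\times Y_1$ with $s=(w,1)$. This section vanishes exactly where $w$ is a homomorphism. The torsion subgroup $\Ext(Y_1,Y_2)[\varpi^N]$ is the locus where $\varpi^Ns$ is a homomorphism. It is quasi-projective over the base and \'etale in the generic fiber. Restricting $\varpi^Ns$ defines over it a homomorphism
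\begin{equation}\label{eq:trunc}
Y_1[\varpi^N]\longrightarrow Y_2[\varpi^N],
\end{equation}
which equals $\varpi^Nw$ along $\sigma_w$. Over an $\breve O$-flat base, every $O_F$-linear homomorphism \eqref{eq:trunc} arises in this way: divide $Y_2\times Y_1$ by the graph of its negative.

Duality defines an involution of $\Ext(Y^\vee,Y)$ with $\sigma_w\mapsto\sigma_{w^\vee}$. Let $B(Y)$ be its fixed part. Since $p$ is odd,
\begin{equation}\label{eq:half}
\Ext(Y^\vee,Y)=B(Y)\times\delta B(Y).
\end{equation}
The second factor classifies principally polarized $X$ in which $Y$ and $s(Y^\vee)$ are Lagrangian. Let $B\to\cM_c$ be $B(Y)$ for the universal $Y$. It has relative dimension $n$. Every $w\in\bW$ defines, via $w\lambda^{-1}$, a section $\sigma_w$ of $B$.

For a lattice $\Lambda\subset V^\sharp$, put $P(\Lambda)=\{w\in W\mid w\Lambda^\vee\subset\Lambda\}$. A coset $\fc=w+P(\Lambda)$ will be called a \emph{cell}. It determines $\Lambda$. A torsion point $x=(Y,X,s)\in B(O_C)$ defines the cell
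$$\fc(x)=\{w\in W\mid(s-w\lambda^{-1})(TY^\vee)\subset TX\},$$
well-defined up to $G$. Its $G$-orbit is locally constant in $x$. For cells $\fc$ and $\fc'$, put $\mu_\fc(\fc')=\vol\{g\in G\mid g\fc=\fc'\}$.

\begin{defn}\label{def:class}
A \emph{class} is a finite $\mathbb C$-linear combination $\xi$ of $J$-equivariant coherent sheaves on $B[\varpi^N]$, for some $c$ and $N$. Its rank at $x\in B[\varpi^\infty](O_C)$ is its generic rank on the component of the smooth generic fiber through $x$. We say that $\xi$ \emph{represents} $f\in\cS(W)$ if one can write $f=\sum a_i1_{\fc_i}$ such that this rank is $\sum a_i\mu_{\fc_i}(\fc(x))$ for all $x$. Viewing $\xi$ on $B$, we define
$$\Int_\xi(w)=\chi(\cM_c,L\sigma_w^*\xi),\qquad w\in\bW_\rs.$$
\end{defn}

Let $Z_\fc\subset B[\varpi^N]$ be the closure of the part of the generic fiber where $\fc(x)\in G\fc$. Then $\xi_\fc=\vol(G_\fc)[\cO_{Z_\fc}]$ represents $1_\fc$, and we write $\Int_\fc$ for its intersection number. So every $f$ is represented by a class. The function $\Int_f$ of the introduction is $\sum a_i\Int_{\fc_i}$. We will also produce classes by derived pushforward along proper $J$-equivariant maps to $B[\varpi^N]$.

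\begin{prop}\label{prop:finite}
The function $\Int_\xi$ is well-defined and locally constant on $\bW_\rs$.
\end{prop}
\begin{proof}
The locus $\sigma_w^{-1}(B[\varpi^N])$ lies in the locus $Z$ where $\varpi^{c'}w^ie$ is a homomorphism for $0\leq i\leq n$. Here $c'$ only depends on $n$, $c$ and $N$. Over $Z$, the group $Y$ is isogenous to $E^{n+1}$ by an isogeny of fixed degree. So $Z$ is quasi-compact, has no point of characteristic $0$, and has no non-basic point. It is thus a proper scheme over some $\breve O/\varpi^k$. A small perturbation of $w$ changes neither $Z$ nor the restriction of $\sigma_w$ to $Z$. Local constancy now follows from Lemma \ref{lem:gysin} below; compare \cite{Mih}.
\end{proof}

\subsubsection{The case of a regular model}
Let $K\subset G\times G^\sharp$ be compact open and fix $K$-stable lattices in $V$ and $V^\sharp$. Imposing a $K$-level structure on the Tate lattices defines a rigid space $M_K$ that is finite \'etale over $(\cN_c\times\cN^\sharp_c)^\rig$. Above an admissible point of the diagonal $\bP^{n-1}\subset\bP^{n-1}\times\bP^n$, the fiber of its period map is $(G\times G^\sharp)/K$. So every double coset $GaK$ defines a smooth closed subspace of $M_K$.

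\begin{defn}\label{def:model}
A \emph{model} of $M_K$ is a flat formal scheme $\cX$ with $J\times J^\sharp$-action, proper and equivariant over $\cN_c\times\cN^\sharp_c$, with generic fiber $M_K$. It is \emph{of finite level} if the following holds for $N\gg0$. Let $T$ be regular and $\breve O$-flat, let $x\in\cX(T)$ have image $Y\in\cN_c^\sharp(T)$, and let $Y_2\in\cN^\sharp_c(T)$. Let $\iota:Y[\varpi^N]\to Y_2[\varpi^N]$ be an isomorphism that lifts, at each $O_C$-point, to an isometry of Tate lattices. Then the map $T^\rig\to M_K$ obtained from $x$ by replacing $Y$ with $Y_2$ and transporting the level structure along $\iota$ extends to $T\to\cX$.

A \emph{diagonal cycle} is a $J$-stable closed formal subscheme $\Delta\subset\cX$ such that $\Delta^\rig$ is the subspace defined by finitely many double cosets $GaK$, and such that the quasi-isogeny $Y^\flat\times E\to Y$ and its inverse are bounded on $\Delta$. Here, $(Y^\flat,Y)$ is the universal pair.
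\end{defn}

Let $\cX$ be regular and let $\Delta_1,\Delta_2$ be diagonal cycles. For $g\in J^\sharp_\rs$, put
$$\Int_\cX(g)=\chi(\cX,\cO_{g\Delta_1}\otimes^L\cO_{\Delta_2}).$$
If $\Delta_i$ belongs to the single double coset $Ga_iK$, we define $f\in\cS(G^\sharp)$ by
\begin{equation}\label{eq:f}
f=\vol(G\cap a_1Ka_1^{-1})^{-1}\,1_\Omega,\qquad\Omega=\{k_1^{-1}k_2\mid(k_1,k_2)\in a_2Ka_1^{-1}\}.
\end{equation}
In general, we sum \eqref{eq:f} over the pairs of double cosets.

\subsection{AT}\label{ss:results}

\begin{thm}\label{thm:A}
Let $\xi$ be a class that represents $f\in\cS(W)$. There exists a transfer $f'\in\cS(W')$ of $(f,0)$ such that, whenever $w'$ matches $w\in\bW_\rs$,
$$\del(w',f')=-\Int_\xi(w)\log(q).$$
\end{thm}

\begin{thm}\label{thm:B}
Let $\cX$ be a regular model of finite level, let $\Delta_1,\Delta_2$ be diagonal cycles, and let $f$ be as in \eqref{eq:f}. There exists a transfer $f'\in\cS(S)$ of $(f,0)$ such that, whenever $\gamma$ matches $g\in J^\sharp_\rs$,
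$$\del(\gamma,f')=-\Int_\cX(g)\log(q).$$
\end{thm}

\begin{cor}\label{cor:parahoric}
Let $K$ be a product of two parahoric subgroups. Theorem \ref{thm:B} applies to the product of the corresponding RZ spaces if that product is regular. In all cases, it applies to the semi-stable resolution of the product described in \S\ref{ss:parahoric}.
\end{cor}

Both theorems rest on the following auxiliary result.

\begin{thm}\label{thm:indep}
If $\xi_1$ and $\xi_2$ represent the same function, then $\Int_{\xi_1}\equiv\Int_{\xi_2}$.
\end{thm}

\section{Vertical Cycles}
The aim of this section is to prove Theorem \ref{thm:indep}. The main point is that the non-basic part of the special fiber of $B[\varpi^N]$ is too small to contribute.

\subsection{Pullback along a section}

\begin{lem}\label{lem:gysin}
Let $\sigma$ be a regular closed immersion of codimension $r$ with conormal bundle $\mathcal C$, and let $\pi$ be a morphism from $T$ to its target. Let $Z\subset T$ be the preimage of $\sigma$, with ideal $I$. Assume that $Z$ is a proper scheme over some $\breve O/\varpi^k$. For a coherent sheaf $\cF$ on $T$,
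$$\chi(\cF\otimes^LL\pi^*\cO_\sigma)=\sum_{i\geq0}\Big(\sum_j(-1)^j\chi\big(Z,\textstyle\bigwedge^j\mathcal C\otimes I^{i-j}\cF/I^{i-j+1}\cF\big)\Big).$$
In particular, this number only depends on $\cF$, $Z$ and $\mathcal C|_Z$. If $\cF$ has dimension $\leq r$, then it depends additively on the $r$-cycle of $\cF$.
\end{lem}
\begin{proof}
By deformation to the normal cone, we may replace $\cF$ by $\mathrm{gr}_I\cF$ and $\sigma$ by the zero section of $\Spec\mathrm{Sym}(\mathcal C|_Z)$. The Koszul complex gives the formula; its graded pieces are exact for $i\gg0$. If $\cF$ has dimension $\leq r$, the result is the degree of the refined Gysin pullback of its cycle \cite[Chapters 6 and 18]{Ful}.
\end{proof}

\subsection{Non-basic points}\label{ss:nonbasic}
Let $k\supset\bF$ be algebraically closed. Let $Y/k$ be an $O_F$-module with covariant Dieudonn\'e module $M_0\oplus M_1$ and Verschiebung $\mathbf V$. Put $D=M_0$, $D'=\mathbf VM_1$ and $\tau=\varpi\mathbf V^{-2}$. Then $Y$ is described by the inclusions
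\begin{equation}\label{eq:DD}
D'\subset D\supset\tau D',
\end{equation}
whose colengths are $r=\dim\Lie_0$ and $s=\dim\Fil_1$. The signatures we use have $r=s=1$.

Assume that $r,s\leq1$ and that $\tau$ has a non-zero slope. The Hodge polygon of $(D',\tau)$ has slopes in $\{1,0,-1\}$, with $1$ and $-1$ occurring at most once. By Mazur's inequality, the break points of the Newton polygon lie on it. The Hodge--Newton decomposition \cite[Theorem 1.6.1]{Katz} applies to $D'$, and hence to $D=D'+\tau D'$. It gives
\begin{equation}\label{eq:HN}
Y=Y^+\times Y^0\times Y^-
\end{equation}
according to the sign of the slopes. Those factors that are non-zero have $(r,s)=(0,1)$, $(0,0)$ and $(1,0)$, respectively. If $Y^\pm$ has rank $h$, then its slope is $\pm1/h$, and the possible lattices $D'$ in its isocrystal form a single chain $\tau^iD'$ with $\tau^hD'=\varpi^{\pm1}D'$. If $Y$ is quasi-polarized, then $Y^+$ and $Y^-$ have the same rank $h$, which we call the \emph{type} of $Y$.

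\begin{lem}\label{lem:dim}
Let $x$ be a non-basic point of $\cM_c$ of type $h$.
\begin{enumerate}
\item The fiber of $B[\varpi^N]$ over $x$ has dimension at most $h-1$.
\item The closure of $x$ has dimension at most $n-h$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Decompose $Y$ and $Y^\vee$ over a geometric point as in \eqref{eq:HN}. An extension between two factors with different signs again has $r,s\leq1$. So it splits, and the splitting is unique in the isogeny category. Thus the corresponding factor of $\Ext(Y^\vee,Y)$ has a single $k$-point. The three remaining factors have Lie algebras of dimensions $h-1$, $0$ and $h-1$. The claim follows from \eqref{eq:half}.

(2) By \eqref{eq:HN}, only finitely many $O_F$-modules with $r=s=1$ are isogenous to $Y_x$ by an isogeny of given degree. So the isogeny correspondences, which are projective over both factors, are quasi-finite at non-basic points. By the dimension formula, we may therefore replace $Y_x$ by an isogenous group. We choose one of the form $Y\times E$ with $Y=Y^+\times Y^0\times(Y^+)^\vee$ over the algebraic closure. Taking $Y^0$ small, we may assume that $\lambda:Y\to Y^\vee$ is a homomorphism that is bijective on $\Lie_0$.

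Let $\kappa$ be the residue field of the resulting point of $\cN_c$. The dimension of its closure equals that of the space of derivations of $\kappa$. A derivation defines a deformation of $Y$ over $\kappa[\varepsilon]$, that is, a pair of maps $k_i:\Fil_i\to\Lie_i$. This assignment is injective, because $\cN_c$ is closed in the universal deformation space.

The deformation preserves $\lambda$. Since $\lambda$ is bijective on $\Lie_0$, the map $k_1$ determines $k_0$. The deformation also preserves the slope filtration, which exists over $\kappa$ by \cite{Zink}. The graded piece $Y^+$ is isoclinic and slope divisible. So it becomes constant over the separable closure of $\kappa$ \cite[\S1]{OZ}, and its deformation is trivial. The line $\Fil_1$ belongs to this graded piece, and $\Lie_1Y^+$ has dimension $h-1$. Hence $k_1$ lies in a space of dimension at most $(n-1)-(h-1)$.
\end{proof}

\begin{prop}\label{prop:vertical}
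Let $\cF$ be a $J$-equivariant coherent sheaf on $B[\varpi^N]$ that is killed by a power of $\varpi$. Then $\Int_\cF\equiv0$.
\end{prop}
\begin{proof}
Let $\cF_0\subset\cF$ be the subsheaf of sections that are killed by a power of an ideal of definition. The generic points of the support of $\cF/\cF_0$ are non-basic. By Lemma \ref{lem:dim}, this support has dimension at most $n-1$. So $\cF/\cF_0$ does not contribute, by Lemma \ref{lem:gysin}.

By d\'evissage, we may now assume that $\cF$ lives over a reduced $J$-stable closed subscheme $\Sigma$ of the reduced locus of $\cM_c$. We use induction on $\dim\Sigma$. The kernel and cokernel of $\cF\to\bigoplus\cF|_{\Sigma_i}$, where the $\Sigma_i$ are the irreducible components of $\Sigma$, lie over a subset of smaller dimension. So it suffices to consider the sum over the $J$-orbit of one component $\Sigma_1$.

Since $\Sigma_1$ is projective, $\phi(w)=\chi(\Sigma_1,L\sigma_w^*(\cF|_{\Sigma_1}))$ is defined for all $w\in\bW$. The section $\sigma_w|_{\Sigma_1}$ only depends on $w$ modulo a lattice, and it meets $B[\varpi^N]$ only for $w$ in a bounded set. Thus $\phi\in\cS(\bW)$. The orbit of $\Sigma_1$ contributes $\vol(J_{\Sigma_1})^{-1}\Orb(w,\phi)$.
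\end{proof}

\subsection{Proof of Theorem \ref{thm:indep}}
\begin{proof}
First assume that $\xi$ has rank zero everywhere. Decompose each of its sheaves into the $\varpi$-power torsion and the flat quotient. The torsion is covered by Proposition \ref{prop:vertical}. The flat quotients have dimension at most $n$, and the corresponding combination of their $n$-cycles vanishes. So they do not contribute, by Lemma \ref{lem:gysin}. Hence, in the situation of Definition \ref{def:class}, $\Int_\xi\equiv\sum a_i\Int_{\fc_i}$.

Any two presentations of $f$ have a common refinement. It remains to show that
\begin{equation}\label{eq:refine}
\Int_\fc\equiv\sum\Int_{\fc'_i}
\end{equation}
if a cell $\fc$ for $\Lambda$ is the disjoint union of cells $\fc_i'$ for $\Lambda'\subset\Lambda$. Consider the formal scheme of isogenies $Y'\to Y$ between objects of $\cM_c$ that respect the framings. It is proper over both factors. Over it, there is a homomorphism $\pi:B(Y')\to B(Y)$ with $\pi\sigma_w=\sigma_w$. It has finite Tor-dimension, since source and target are formally smooth over the base. Its kernel is torsion, and it is \'etale in the generic fiber.

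In $B(Y)$, take the closure of those generic torsion points where the pair consisting of the Tate lattice of $Y'$ and the cell lies in the $G$-orbit of $(\Lambda',\fc)$. Let $\zeta$ be its structure sheaf, multiplied by the volume of the stabilizer of this pair. The pushforward of $\zeta$ to $B$ has ranks $\mu_\fc$. The pushforward of $L\pi^*\zeta$ has ranks $\sum\mu_{\fc'_i}$. Both have intersection number $\chi(L\sigma_w^*\zeta)$, which proves \eqref{eq:refine}.
\end{proof}

We say that \emph{AT holds for $f$} if Theorem \ref{thm:A} holds for one class that represents $f$. By Theorem \ref{thm:indep} and Lemma \ref{lem:absorb}, it then holds for all such classes.

A cell for a lattice of the form $\Lambda\oplus\varpi^bO_Fe$, with $\Lambda\subset V$, will be called \emph{split}. It is a product $\fc_1\times\fc_2\times\fc_3$ in the coordinates $(A,u,d)$. The factor $\fc_1$ is a coset of $P(\Lambda)\subset\Herm(V)$, and the other two become arbitrarily small as $b\to\infty$. Over $Z_\fc$, the universal group is $Y\times E$ with $Y\in\cN_c$. After rescaling $u$ and $d$ by constants,
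\begin{equation}\label{eq:split}
B=B(Y)\times\Ext(E,Y)\times F_0/O_{F_0},\qquad\sigma_w=(\sigma_A,\sigma_u,\sigma_d).
\end{equation}
The variable $d$ only contributes the factor $1_{\fc_3}(d)$, and we often suppress it.

\section{Fourier Transform}
From now on, $\sF$ acts on $\cS(W)$ in the variable $u$. The aim of this section is the following result.

\begin{thm}\label{thm:fourier}
If AT holds for $f$, then it holds for $\sF f$.
\end{thm}

We will subtract the same explicit singular term from both sides of the AT identity, and show that both remainders anticommute with $\sF$.

\subsection{The singular term}\label{ss:singular}
Let $L_0/F_0$ be a finite extension such that $L=L_0\otimes F$ is a field. Let $\pi$ be a uniformizer of $L_0$, $q_0$ its residue cardinality and $|\cdot|$ its normalized absolute value. There are two hermitian lines $U$, $\bU$ over $L$. They are distinguished by the parity of the valuation of their $L_0$-valued quadratic form $Q_L$. We view them as hermitian spaces over $F$ via the trace. Let $d^\times x$ be the $L^\times$-invariant measure on $U\setminus0$ that gives $O_L^\times$-orbits volume $1$. For $\varphi\in\cS(U)$ and $y\in\bU\setminus0$, put
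$$\sI\varphi(y)=\int_{|Q_L(x)|>|Q_L(y)|}\varphi(x)\,d^\times x,\qquad\sK\varphi(y)=\int\varphi(x)\min\Big(1,\Big|\frac{Q_L(x)}{Q_L(y)}\Big|\Big)d^\times x.$$

\begin{lem}\label{lem:K}
As operators with values in distributions, $\sK=\sI+\sF\,\sI\,\sF^{-1}$.
\end{lem}
\begin{proof}
All terms factor through the average over $O_L^\times$. Index the characteristic functions $1_k$ of the $O_L$-lattices in $U$ and $\bU$ by the valuation of $Q_L$ on a generator, shifted such that $\sF1_k=q_0^{-k}1_{-k}$. With sums over odd $j>0$, we have $\sI1_k=\sum1_{k+j}$ and $\sK1_k=\sum(1_{k+j}+q_0^{-j}1_{k-j})$. The claim follows.
\end{proof}

Now fix a separable characteristic polynomial for $A$, and write $F_0[A]=\prod L_{0,i}$. Let $I$ be the set of those $i$ for which $L_i=L_{0,i}\otimes F$ is a field, and let $r_i$ be the residue degree of $L_{0,i}/F_0$. The hermitian spaces with a self-adjoint endomorphism of this characteristic polynomial are the hermitian $F[A]$-modules $U_\epsilon$ of rank one, where $\epsilon\in\{\pm1\}^I$. Each $U_\epsilon$ is isometric to $V$ or to $\bV$, and changing one sign exchanges the two cases. For $i\in I$, let $\sI_i$ be the operator $\sI$ in the $i$-th component of $u$. For $f\in\cS(W)$, we obtain a function on a dense open subset of $\bW_\rs$ by
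\begin{equation}\label{eq:R}
R_f=\sum_{i\in I}r_i\,\sI_i\Orb(\,\cdot\,,f).
\end{equation}

\subsection{Kudla--Rapoport divisors}
Let $\cN^\square$ be the RZ space of principally polarized $O_F$-modules of signature $(1,m-1)$. Its hermitian space $\bV^\square$ has no self-dual lattice. For $0\neq y\in\bV^\square$, the zero locus $\cZ(y)$ of $\sigma_y$ is a Cartier divisor \cite{KR}. We use the following theorem of Li--Zhang \cite[\S5.3, \S6.3 and \S6.4]{LZ}.

\begin{thm}\label{thm:LZ}
For an irreducible curve $\Sigma$ in the reduced locus of $\cN^\square$, the function $\Phi(y)=\Sigma\cdot\cZ(y)$ extends to a Schwartz function with $\sF\Phi=-\Phi$.
\end{thm}

We need its analog for horizontal curves. For $Y\in\cN^\square(O_C)$, let $\ell(y)$ be the valuation at $Y$ of an equation for $\cZ(y)$.

\begin{prop}\label{prop:CM}
Assume that $\bV^\square=\bU\oplus\bV'$, where $\bU$ is a hermitian line over $L$. Assume that all elements of $\bV'$, and the action of $L$ on $\bU$, lift to $Y$ in the isogeny category. Then the Tate lattice $\Lambda$ of $Y$ is a self-dual lattice in $U\oplus\bV'$, where $U$ is the other hermitian line. The function
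$$\Phi=\ell-v(\pi)\,\sI1_\Lambda$$
extends to a Schwartz function on $\bV^\square$ with $\sF\Phi=-\Phi$.
\end{prop}
\begin{proof}
\emph{Step 1. A one-dimensional group.} By \cite{Far} and \cite[Theorem B]{SW}, the preimage of the line $\Lie_0Y\otimes C$ under the logarithm of $Y^\rig$ is the generic fiber of a one-dimensional $p$-divisible group $Y^\natural$ over $O_C$. It has the same Tate module as $Y$. Let $\mathbf t$ be a generator of $TE$, viewed in the universal cover $\widetilde E(O_C)$. Universal covers only depend on the reduction modulo $\varpi$. So each $y\in\bV^\square$ defines an element $y(\mathbf t)\in\widetilde Y(O_C)$. Its logarithm lies in $\Lie_0$, because $\Fil E=\Fil_0E$. Let $[y]\in Y^\natural(O_C)$ be its image. Let $\kappa(y)$ be the valuation of a coordinate at $[y]$ if this point lies in the identity component, and put $\kappa(y)=0$ otherwise.

\emph{Step 2. We claim that $\kappa=v(\pi)\sK1_\Lambda$.} Up to isogeny, $Y=Y_1\times(E\otimes\bV')$, where $Y_1$ has an $L$-action. Let $U$ be the rational Tate module of $Y_1$. The field $L$ acts on $\Lie_0Y_1\otimes C$ through an $F$-embedding $\alpha$. Because of the polarization, $\Lie_1Y_1\otimes C$ is the sum of all conjugate-linear embeddings except $\bar\alpha$. The identity component of $Y^\natural$ has Tate module $\Lambda\cap U$ and is isogenous to a Lubin--Tate group for $L$.

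We use the description of universal covers as sections of vector bundles on the Fargues--Fontaine curve \cite[Chapter 4]{FF}, \cite[\S5]{SW}. On the curve for $L$, the Lubin--Tate group and $Y_1$ define line bundles $\mathcal E^\natural\subset\mathcal E$. Each embedding of $L$ in $C$ defines a point, and $\mathcal E/\mathcal E^\natural=\Lie_1Y_1\otimes C$. As a section of $\mathcal E^\natural$, an element $0\neq x\in U$ has divisor $\alpha$. For $0\neq y\in\bU$, the divisor of $y(\mathbf t)$ in $\mathcal E$ is the pullback of that of $\mathbf t$, which is the sum of all conjugate-linear embeddings. So its divisor in $\mathcal E^\natural$ is $\bar\alpha$.

Write $H^0(\mathcal E^\natural)=\mathbf B^{\varphi^2=\pi}$, where $\mathbf B$ and $\varphi$ are the period ring and Frobenius for $L_0$. Galois conjugation of the curve is induced by $\varphi$. Comparing divisors, $y(\mathbf t)=a\varphi(x)$ for some $a\in L^\times$. Put $\rho=y(\mathbf t)/x$. The polarization induces both hermitian forms, so
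\begin{equation}\label{eq:ratio}
Q_L(y)/Q_L(x)=\rho\,\varphi(\rho)=a\bar a\pi.
\end{equation}
In particular, $U\not\cong\bU$.

For an element $b=(b_k)_{k\geq0}$ of the universal cover of the Lubin--Tate group, put $v^\flat(b)=\lim q_0^{2k}v(b_k)$. If $b=\sum_k\pi^{-k}[\beta^{q_0^{2k}}]$ in $\mathbf B$, this is the valuation of $\beta$. Hence $\varphi$ multiplies $v^\flat$ by $q_0$, and $\pi$ multiplies it by $q_0^2$. By \eqref{eq:ratio}, $v^\flat(y(\mathbf t))/v^\flat(x)=|Q_L(x)/Q_L(y)|\neq1$. Therefore,
$$v^\flat(y(\mathbf t)-x)=v^\flat(x)\min(1,|Q_L(x)/Q_L(y)|).$$
Let $\Lambda_0\subset\Lambda\cap U$ be the Tate module of the Lubin--Tate group. Under an isogeny of one-dimensional formal groups, the valuation of a point is the sum of the valuations of its preimages. Applying this to $\pi^k$ and letting $k\to\infty$, we find that the image of $b\notin U$ in $Y^\natural$ has valuation
$$\vol(\Lambda_0)^{-1}\int_{\Lambda\cap U}v^\flat(b-x)\,dx.$$
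A generator of $\Lambda_0$ has $v^\flat=v(\pi)/(1-q_0^{-2})$. So $\vol(\Lambda_0)^{-1}v^\flat(x)\,dx=v(\pi)\,d^\times x$. Finally, for $y'\in\bV'$, the point $[y+y']$ lies in the identity component if and only if $x_0+y'\in\Lambda$ for some $x_0\in U$. It is then the image of $y(\mathbf t)-x_0$. This proves the claim.

\emph{Step 3. There is a constant $t_0\geq0$ with $\ell=\max(\kappa-t_0,0)$.} Sending $(X,s)$ to the image of $s(\mathbf t)$ in $X$ defines an $O_F$-linear homomorphism $\Ext(E,Y)\to Y$. On Lie algebras, it takes values in $\Lie_0$. So its generic fiber is a homomorphism
$$\theta:\Ext(E,Y)^\rig\longrightarrow Y^{\natural,\rig},\qquad\theta(\sigma_y)=[y].$$
By Step 2, $\theta$ is non-zero near the origin, hence injective there. Every point of the source tends to $0$ under powers of $\varpi$. So the kernel of $\theta$ is torsion. A torsion point is determined by the Tate module of $X$, that is, by its image under $\theta$. Thus $\theta$ is injective.

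The formal group of $\Ext(E,Y)$ is one-dimensional, and $\ell(y)$ is the valuation of its coordinate $z$ at $\sigma_y$. An injective analytic function on the open unit disc with $\theta(0)=0$ satisfies $v(\theta(z))=v(z)+t_0$ for a constant $t_0$, and has image $\{v>t_0\}$. The assertion follows.

\emph{Step 4. Let $\bL=\Hom(E_\bF,Y_\bF)$. Then $\kappa\geq t_0$ on $\bL^\vee$.} We use the notation \eqref{eq:DD} for $Y_\bF$. An extension of $E$ by $Y$ is given by adjoining a vector $(y,1)$ to $D'$ and $D$. Hence
$$\Ext(E,Y)(\bF)=\{y\in\bV^\square\otimes_F\breve F\mid\tau y-y\in D\}/D'.$$
Put $D_{-1}=D'$ and $D_j=D+\tau D+\dots+\tau^jD$. Let $k\geq0$ be minimal such that $D_k$ is $\tau$-stable. The largest $\tau$-stable lattice in $D'$ is $\bL\otimes\breve O$. Since the polarization is principal, duality gives $D_k=\bL^\vee\otimes\breve O$.

For $0\leq j<k$, the map $\tau$ induces a bijection from the line $D_j/D_{j-1}$ to $D_{j+1}/D_j$. So $\tau-1:D_{k-1}/D_{-1}\to D_k/D_0$ is bijective. It follows that $\{y\in D_k\mid\tau y-y\in D\}/D'$ projects isomorphically onto the line $D_k/D_{k-1}$. The same holds over every perfect $\bF$-algebra. So this subgroup is a connected curve in $\Ext(E,Y)$, and it contains $\bL^\vee/\bL$.

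The group $\Ext(E,Y)$ is formally smooth of relative dimension one. Its identity component is therefore a smooth $\varpi$-adic formal curve with irreducible special fiber. The function $\theta$ has Gauss valuation $t_0$ on it, as one sees on the residue disc of the origin. So $v(\theta)\geq t_0$ on the whole component.

\emph{Step 5.} By Steps 3 and 4, $\kappa-\ell=\min(\kappa,t_0)$ is invariant under translation by $\bL^\vee$. So its Fourier transform is supported on $\bL$, as is $\ell$. By Step 2 and Lemma \ref{lem:K}, $\kappa=v(\pi)(\sI1_\Lambda+\sF\sI1_\Lambda)$, and thus $\sF\kappa=\kappa$. Hence
$$\Phi+\sF\Phi=\ell+\sF\ell-\kappa=\ell-\sF(\kappa-\ell)$$
is supported on $\bL$. This distribution is $\sF$-invariant, so it is also invariant under translation by $\bL^\vee\supsetneq\bL$. It therefore vanishes. Since $\Phi$ and $\sF\Phi$ have compact support, $\Phi$ is a Schwartz function.
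\end{proof}

\subsection{The geometric side}

\begin{prop}\label{prop:geom}
For $f\in\cS(W)$, there are classes $\xi$ and $\hat\xi$ that represent $f$ and $\sF f$ and have the following property. For every $(A,d)$ such that $A$ has separable characteristic polynomial, there is an identity of locally integrable functions of $u\in\bV$, viewed as distributions,
$$\sF(\Int_\xi-R_f)=-(\Int_{\hat\xi}-R_{\sF f}).$$
\end{prop}
\begin{proof}
We may assume that $f=1_{\fc_1}\otimes\varphi$, where $\fc_1$ is a coset of $P(\Lambda)$ for a lattice $\Lambda\subset\Lambda^\vee\subset V$, and where $\varphi$ is a function on $\Lambda^\vee/\Lambda$. Let $V^-$ be $V$ with the opposite form. Consider the self-dual lattice
$$\Lambda^\square=\{(x,z)\in\Lambda^\vee\times\Lambda^\vee\mid x-z\in\Lambda\}\subset V\oplus V^-$$
and the space $\cN^\square$ for $\bV^\square=\bV\oplus V^-$. Inside $B(Y)\times\cN^\square$, consider the generic torsion points where the second group $Y^\square$ is isogenous to $Y\times(E\otimes V^-)$, compatibly with the framings, and where the cell and the Tate lattice of $Y^\square$ lie in the $G$-orbit of $(\fc_1,\Lambda^\square)$. Let $T$ be their closure, and let $G_1\subset G$ be the stabilizer of this pair.

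For $z\in\Lambda^\vee\subset V^-$, there is a map $\Ext(E,Y)\to\Ext(E,Y^\square)$ over $T$ that sends $\sigma_u$ to $\sigma_{u+z}$. Let $\xi_z$ be $\vol(G_1)$ times the derived preimage of the zero section, pushed forward to \eqref{eq:split}. It represents $1_{\fc_1}\otimes1_{z+\Lambda}$. Put
$$\xi=\sum_{z\in\Lambda^\vee/\Lambda}\varphi(z)\xi_z,\qquad\hat\xi=\sum_{z\in\Lambda^\vee/\Lambda}\sF\varphi(z)\xi_z.$$
Fix $A$, and let $Z\subset T$ be the preimage of $\sigma_A$. Then $\Int_{\xi_z}(A,u)$ is $\vol(G_1)$ times the intersection number of $\cZ(u+z)$ with the derived preimage of $\sigma_A$ in $T$. This number vanishes for $z\notin\Lambda^\vee$, and only depends on $z$ modulo $\Lambda$, because $\Lambda\subset V^-$ consists of homomorphisms over $T$.

We claim that $Z$ has no non-basic points. Indeed, over $Z$ the idempotents of $F[A]$ decompose the isocrystal of $Y$. Each summand has rank one over a field factor, so it is isoclinic. Its slope is then locally constant. Hence $Z$ is $\varpi$-adic. Its generic fiber is \'etale over the fixed scheme of $A$ on $\bP^{n-1}$, which is finite and reduced.

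The centralizer $J_A$ is a torus. Since the orbit of $A$ is closed, it acts properly and cocompactly on $Z$. Let $\Gamma\subset J_A$ be a small discrete cocompact subgroup. Then $\Gamma\backslash Z$ is the union of a finite flat $\breve O$-scheme and a proper $\breve O/\varpi^k$-scheme. So it is the completion of a proper $\breve O$-scheme. As $\dim T=n$ and $\sigma_A$ has codimension $n-1$, deformation to the normal cone shows that the derived preimage is a $1$-cycle on $\Gamma\backslash Z$, up to sheaves of dimension $0$. The latter do not contribute. The horizontal components of this cycle have multiplicity one.

We determine these components. The fixed points of $A$ on $\bP^{n-1}(C)$ correspond to the $F_0$-embeddings $L_{0,i}\to C$. If $i\notin I$, such a point does not occur: the two factors of $L_i$ would cut out $O_F$-modules with $r\neq s$. If $i\in I$, it occurs, by the existence of $p$-divisible groups with a given CM type. Proposition \ref{prop:CM} applies to it with $L=L_i$. So the rational Tate module of $Y$ is obtained from $(\bV,A)$ by changing the $i$-th sign; write it as $(V,A_i)$. The points of $Z$ over this fixed point are the $g\in G/G_1$ with $A_i\in g\fc_1$, and $Y^\square$ has Tate lattice $g\Lambda^\square$ there.

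For each $i\in I$, the numbers $v(\pi)$ for the embeddings of $L_{0,i}$ sum to $r_i$. So the terms $v(\pi)\sI1_{g\Lambda^\square}(u+z)$, weighted by $\vol(G_1)$, add up to $R_{1_{\fc_1}\otimes1_{z+\Lambda}}(A,u)$. By Theorem \ref{thm:LZ} and Proposition \ref{prop:CM},
$$\big(\Int_{\xi_z}-R_{1_{\fc_1}\otimes1_{z+\Lambda}}\big)(A,u)=\sum_{\gamma\in\Gamma}\Phi(\gamma u+z)$$
for some $\Phi\in\cS(\bV^\square)$ with $\sF\Phi=-\Phi$. The sum converges locally in $L^1$, because the volume of the intersection of a lattice with its $\gamma$-translate decays exponentially. The Fourier transform of $V^-$ is inverse to that of $V$. Pairing with $\varphi$ in the variable $z$ gives the result.
\end{proof}

\subsection{The analytic side}
Write $w'\in W'$ as $(A,x,x^*,d)$, where $x$ is the upper right block and $x^*$ is $Q(e)$ times the lower left block. Matching then means that $d$ and the characteristic polynomials of $A$ agree, and that $x^*A^ix=\langle A^iu,u\rangle$ for all $i$. Let $\widehat{f'}$ be the Fourier transform in $(x,x^*)$ for the quadratic form $x^*x$. Let $\gamma_U=\pm1$ be the Weil index of a hermitian space $U$; it equals $1$ if and only if $U$ has a self-dual lattice.

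\begin{prop}\label{prop:ana}
Let $f'$ be a transfer of $(f,0)$. Then $f''=\gamma_V\widehat{f'}$ is a transfer of $(\sF f,0)$. In the sense of Proposition \ref{prop:geom},
$$\sF(\Der_{f'}-R_f)=-(\Der_{f''}-R_{\sF f}).$$
\end{prop}
\begin{proof}
Fix $A$ with separable characteristic polynomial. Identify both vector spaces with $F_0[A]$, such that the pairing is the trace form. For a Schwartz function $\beta$ on $F_0[A]^2$, put
$$O(\beta,s)(x,x^*)=\eta(x)\int_{F_0[A]^\times}\beta(h^{-1}x,hx^*)\,\eta(h)|h|^s\,dh.$$
Here, $\eta$ and $|\cdot|$ are composed with the norm, and the maximal compact subgroup has volume one. We use the same notation for factors of $F_0[A]$. Integrating first over $H$ modulo the centralizer of $A$, we obtain $\Orb(w',f',s)=O(\phi_s,s)$. The Schwartz function $\phi_s$ depends polynomially on $q^{\pm s}$, and its formation commutes with the Fourier transform.

Let $i\in I$. We view $O(\beta,0)$, for $\beta\in\cS(L_{0,i}^2)$, as a function on the two hermitian lines over $L_i$ via $Q_L(u)=xx^*$. Decompose both variables under the unit group. Products with different characters have $O(\beta,s)=0$, and so do their Fourier transforms. The other products are spanned by the functions
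$$\text{(a)}\ \ 1_{\ord x\geq k}\,1_{\ord x^*\geq l},\qquad\text{(b)}\ \ \chi(xx^*)\,1_{\ord x=k}\,1_{\ord x^*=l}\quad(\chi\text{ ramified}).$$
In both cases, $O(\beta,0)$ is supported on the line $U$ with $\ord Q_L\equiv k+l$ modulo $2$. The transform $\hat\beta$ is a multiple of a function of the same kind, with the same line. We have
\begin{equation}\label{eq:rankone}
O(\hat\beta,0)=\gamma_U\,\sF O(\beta,0),\qquad-\partial_sO(\beta,s)|_{s=0}=r_i\log(q)\,\sI\,O(\beta,0)\ \text{ on the other line}.
\end{equation}
The first identity is the compatibility of transfer and Fourier transform in rank one \cite[\S4]{Z14}. It is immediate in case (a) and is the Davenport--Hasse relation in case (b). For the second identity, in case (a),
$$O(\beta,s)(1,x^*)=(-q^{r_is})^k\sum_{j=0}^{\ord x^*-k-l}(-q^{r_is})^j,$$
and $-\sum_{j=0}^m(-1)^jj=(m+1)/2$ for odd $m$. In case (b), both sides vanish.

Translating $\beta$ by a uniformizer multiplies $O(\beta,s)$ by $-q^{\pm r_is}$ and commutes with the Fourier transform. So we may replace $\phi_s$ by a finite sum $\sum_\beta\beta\otimes\phi_{\beta,s}$. Here $\beta$ runs over distinct products, indexed by $I$, of functions (a) or (b) with $k=0$, and $\phi_{\beta,s}$ lives on the split factors. With one $\chi$ fixed for each character of the units, the functions $O(\beta,0)$ are linearly independent. Each is supported on a single space $U_{\epsilon(\beta)}$.

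If $U_{\epsilon(\beta)}\cong V$, then the term for $\beta$ contributes to $\Der_{f'}$ only on those $U_\epsilon$ where $\epsilon$ differs from $\epsilon(\beta)$ in exactly one sign. By \eqref{eq:rankone}, these contributions add up to $R_f$. If $U_{\epsilon(\beta)}\cong\bV$, then $O(\phi_{\beta,0},0)=0$, because $f'$ is a transfer of $(f,0)$. Hence
$$\Der_{f'}-R_f=-\log(q)^{-1}\sum_{U_{\epsilon(\beta)}\cong\bV}O(\beta,0)\otimes\partial_sO(\phi_{\beta,s},s)|_{s=0}.$$
On the split factors, the linear and the hermitian spaces coincide, and $O(\,\cdot\,,s)$ commutes with the Fourier transform for $s$ near $0$. Now apply the same computation to $f''$, that is, to $\gamma_V\sum\hat\beta\otimes\hat\phi_{\beta,s}$. By \eqref{eq:rankone} and $\gamma_V\gamma_\bV=-1$, both assertions follow for our $A$. The transfer identity extends to all regular semi-simple elements by local constancy.
\end{proof}

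\subsection{Proof of Theorem \ref{thm:fourier}}
\begin{proof}
Take $\xi$ and $\hat\xi$ from Proposition \ref{prop:geom}, and choose a transfer $f'$ with $\Der_{f'}=\Int_\xi$. By Propositions \ref{prop:geom} and \ref{prop:ana}, $\Der_{f''}=\Int_{\hat\xi}$ on a dense subset of $\bW_\rs$. Both sides are locally constant.
\end{proof}

\section{Arithmetic Transfer}\label{s:AT}
In this section, we prove Theorem \ref{thm:A}. We first establish three more properties of the space of functions for which AT holds (\S\ref{ss:three}). Then we show that no non-zero distribution can annihilate this space (\S\ref{ss:dist} and \S\ref{ss:proofA}).

\subsection{Reductions}\label{ss:three}

\begin{lem}\label{lem:support}
Fix a lattice $\Lambda\subset V^\sharp$, a bounded subset of $W$, and integers $i,m\geq0$. For $k\gg0$ and all $w_0$ in this subset, $\Int_{w_0+P(\varpi^k\Lambda)}$ is supported on the elements $w$ with
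$$\langle w^ie,e\rangle-\langle w_0^ie,e\rangle\in\varpi^mO_{F_0}.$$
In particular, if AT holds for $f$, then it holds for $\psi(b\langle Au,u\rangle)f$ for all $b\in F_0$.
\end{lem}
\begin{proof}
Choose $r$, independently of $k$ and $w_0$, with $\varpi^rw_0\in P(\Lambda)$, $\varpi^re\in\Lambda$ and $\varpi^r\Lambda\subset\Lambda^\vee$. Over $Z_\fc$, rescale the framing so that $Y$ has Tate lattice $\Lambda$. Put $N=2k+r$. The homomorphism \eqref{eq:trunc} equals $\varpi^rw_0\lambda^{-1}$ in the generic fiber and $\varpi^rw\lambda^{-1}$ along $\sigma_w$. Composing $i$ copies of it with $\varpi^r\lambda$, $\varpi^re$ and $\varpi^re^\vee$ gives an endomorphism of $E[\varpi^N]$. Generically, this is the scalar $\varpi^{(2i+3)r}\langle w_0^ie,e\rangle$. By flatness, it equals this scalar everywhere, which proves the first claim.

The function $\langle Au,u\rangle$ is a polynomial in the $\langle w^ie,e\rangle$. So, for a decomposition of $f$ into small cells, multiplying $f$ by $\psi(b\langle Au,u\rangle)$ multiplies the intersection number by the same function. The same is true on the analytic side.
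\end{proof}

For $t\in F_0$, define $\nu_t(A,u,d)=(A+tuu^*,u,d)$ on $W$ and $\bW$.

\begin{lem}\label{lem:shear}
If AT holds for $f$, then it holds for $f\circ\nu_t^{-1}$.
\end{lem}
\begin{proof}
The automorphism $A\mapsto A+txx^*$ of $W'$ commutes with $H$, preserves the transfer factor, and corresponds to $\nu_t$ under matching. So it suffices to show that $\Int_{\nu_t\fc}\circ\,\nu_t=\Int_\fc$ for the split cells in a suitable decomposition of $f$.

Fix $\Lambda$, and choose $r$ with $\varpi^r\fc_2\subset\Lambda$ for all cells. Shrink the $\fc_2$ to cosets of $\varpi^{N-r}\Lambda$, where $t\varpi^{N-2r}\in O_{F_0}$. Then $\nu_t\fc$ is again a cell. Let $T$ be the flat part of $\Ext(E,Y)[\varpi^N]$, and let $y:E[\varpi^N]\to Y[\varpi^N]$ be its homomorphism \eqref{eq:trunc}. Then $t\varpi^{N-2r}yy^\vee$ defines a point of $B(Y)(T)$ that equals $\sigma_{tuu^*}$ along $\sigma_u$. Translation by this point identifies $Z_\fc$ with $Z_{\nu_t\fc}$, as can be checked in the generic fiber. It also identifies their intersections with $\sigma_w$ and $\sigma_{\nu_tw}$. We conclude by Lemma \ref{lem:gysin}.
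\end{proof}

\begin{lem}\label{lem:induction}
Assume that $n=1$, or that Theorem \ref{thm:A} holds for $n-1$. Then AT holds for every $f$ that is supported on $Q(u)\neq0$.
\end{lem}
\begin{proof}
We may take $f=1_\fc$ for a small split cell. By Lemma \ref{lem:support}, $Q(u)$ stays in a compact subset of $F_0^\times$ on the support of $\Int_\fc$.

If $n=1$, then all elements with $Q(u)\neq0$ are regular semi-simple. Choose a transfer $f'$ with support in $x^*x\neq0$. Then $\Int_\fc$ and $\Der_{f'}$ are $J$-invariant Schwartz functions on $\bW_\rs$. So they are orbital integrals, and Lemma \ref{lem:absorb} applies.

Let $n\geq2$. Both $f$ and $\Int_\fc$ are invariant under scaling $u$ by $1+\varpi^NO_F$, because this group acts trivially on $\Ext(E,Y)[\varpi^N]$. So it suffices to treat the finitely many relevant cosets $t(1+\varpi^NO_{F_0})$ of values of $Q(u)$ one at a time.

Fix $u\in\bV$ and $u_1\in V$ with $Q(u)=Q(u_1)=t$. The pairs $(V,u_1)$ and $(\bV,u)$ form an instance of our setting for $n-1$; let $G^\flat\subset G$ be the stabilizer of $u_1$. By \eqref{eq:split}, $\xi^\flat=L\sigma_u^*\xi_\fc$ is a class for this instance, and $\Int_{\xi^\flat}(A)=\Int_\fc(A,u)$. In the generic fiber, $\sigma_u$ meets the torsion subgroup transversally, along the preimage of a hyperplane of $\bP^{n-1}$. So the rank of $\xi^\flat$ at a point with cell $\fc'$ is $\vol\{g\in G\mid g\fc_1=\fc',\ u_1\in g\fc_2\}$. Choose $\alpha\in\cS(G)$ with $\int_{G^\flat}\alpha(hg)\,dh=1$ whenever $u_1\in g\fc_2$. Then $\xi^\flat$ represents
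$$f^\flat(A)=\int_G\alpha(g)f(g^{-1}Ag,g^{-1}u_1)\,dg,$$
and $\Orb(A,f^\flat)=\Orb((A,u_1),f)$.

By assumption, there is a transfer $f'^\flat\in\cS(M_n(F_0))$ of $(f^\flat,0)$ with $\Der_{f'^\flat}=\Int_{\xi^\flat}$. The group $H$ acts transitively on each level set of $x^*x$ over $F_0^\times$, with stabilizer $GL_{n-1}(F_0)$. Using a local section of $H\to H/GL_{n-1}(F_0)$ with values in $GL_n(O_{F_0})$, we spread out $f'^\flat$ to a function $f'$ such that
$$\Orb((A,e_n,t'e_n^*),f',s)=1_{t(1+\varpi^NO_{F_0})}(t')\Orb(A,f'^\flat,s).$$
Here $e_n$ is the last standard vector. The transfer factors on the two sides agree, and so do the notions of matching. The sum of these $f'$ over all cosets is the desired transfer.
\end{proof}

\subsection{Invariant distributions}\label{ss:dist}
In this subsection only, $F$ is any \'etale quadratic algebra over any $p$-adic field $F_0$. Let
$$\mathfrak N=\{(A,u)\in\Herm(V)\times V\mid\langle A^iu,u\rangle=0\text{ for all }i\geq0\}.$$
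We use the following theorem of Aizenbud \cite[\S6]{Aiz}; see \cite[\S4]{Z14} for this formulation and for the unitary case.

\begin{thm}\label{thm:aiz}
Let $\Herm_0(V)$ be the traceless part of $\Herm(V)$, and let $T$ be a $U(V)$-invariant distribution on $\Herm_0(V)\times V$. Assume that $T$, and its Fourier transforms in $A$, in $u$, and in both variables, are supported on the points of $\mathfrak N$ with $A$ nilpotent. Then $T=0$.
\end{thm}

The group $SL_2(F_0)$ acts in the variable $u$ by the Weil representation. The upper unipotent elements act by $\psi(bQ(u))$, and the Weyl element acts by a multiple of $\sF$.

\begin{prop}\label{prop:dist}
Let $T$ be a distribution on $\Herm(V)\times V$ that is invariant under $U(V)$, under $SL_2(F_0)$, under all $\nu_t$, and under multiplication by all $\psi(b\langle Au,u\rangle)$. Then $T=0$.
\end{prop}
\begin{proof}
We use induction on $n$. Let $n=1$. If $F$ is a field, then $T$ and $\sF T$ are supported on $u=0$, so $T=0$. If $F$ is split, then a partial Fourier transform turns the Weil representation into the linear action on $\cS(F_0^2)$. The invariant distributions there are spanned by the Dirac measure and the Haar measure. The group $U(V)=F_0^\times$ acts on them by $|\cdot|^{\pm1}$, so again $T=0$. Now let $n\geq2$.

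\emph{Step 1. $T$ is supported on $\mathfrak N$.} This only uses the invariance under $SL_2(F_0)$ and $\psi(b\langle Au,u\rangle)$. By Bernstein's localization principle \cite[\S1.4]{Ber}, we may fix $A$. The stabilizer of $T$ in the metaplectic group of $V\otimes F_0^2$ is closed, so it is a $p$-adic Lie group. Its Lie algebra contains $\mathfrak{sl}_2(F_0)$ and the line spanned by $\left(\begin{smallmatrix}0&A\\0&0\end{smallmatrix}\right)$. These generate $\mathfrak{sl}_2(F_0[A])$. So $T$ is fixed by $\psi(b\langle A^iu,u\rangle)$ for small $b$. Conjugating by the diagonal torus, this holds for all $b$.

\emph{Step 2. On the support of $T$, the semi-simple part of $A$ is scalar.} On $\mathfrak N$, the space $F[A]u$ is totally isotropic. So $\nu_t$ changes neither the characteristic polynomial of $A$ nor its restriction to $F[A]u$. By the localization principle, we may assume that $T$ is supported over a single characteristic polynomial $\chi$ with at least two distinct roots. We have to show that $T=0$.

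Let $\mathcal R=F_0[X]/(\chi)$. By Step 1, $T$ is fixed by the upper unipotent elements of $SL_2(\mathcal R)$. It is also fixed by the Weyl element. Hence it is an eigendistribution for $u\mapsto P(A)u$, for all $P\in\mathcal R^\times$. Conjugating $\nu_t$ by these maps shows that $T$ is invariant under $A\mapsto A+t(Pu)(Pu)^*$. On $\mathfrak N$, these transformations compose additively. Since the $P\otimes P$ span the symmetric tensors, $T$ is invariant under
\begin{equation}\label{eq:tensor}
A\longmapsto A+\sum_j\langle\,\cdot\,,P_ju\rangle P_j'u
\end{equation}
for every symmetric tensor $\sum P_j\otimes P'_j\in\mathcal R\otimes\mathcal R$.

The semi-simple part $A_0$ of $A$ lies in finitely many closed orbits. By Frobenius descent \cite[\S1.5]{Ber}, we may fix it. Let $L_0\subset\mathcal R$ be a field factor of $F_0[A_0]$. The corresponding summand $V_1\subset V$ is a hermitian space over $L_0\otimes F$ of dimension less than $n$. Pairing with test functions in the variables of the other summands, we obtain $U(V_1)$-invariant distributions $T_1$ on $\Herm(V_1)\times V_1$.

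By the above, they are invariant under $SL_2(L_0)$ and under the characters of the $L_0$-valued function $\langle Au_1,u_1\rangle$. Taking $P_j$ and $t^{-1}P_j'$ in \eqref{eq:tensor} to be dual bases of $L_0/F_0$ shows that they are invariant under the map $\nu_t$ of $V_1$, for all $t\in L_0^\times$. By induction, $T_1=0$, and hence $T=0$.

\emph{Step 3.} The Fourier transform in $A$ exchanges the maps $\nu_t$ with the multiplications by $\psi(b\langle Au,u\rangle)$. So Steps 1 and 2 apply to all partial Fourier transforms of $T$. After pairing with a test function of the trace of $A$, Theorem \ref{thm:aiz} gives $T=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{ss:proofA}
\begin{proof}
We use induction on $n$. Let $\mathcal A\subset\cS(W)$ be the subspace of functions for which AT holds, and let $\mathcal Q=\cS(W)/\mathcal A$. The group $G$ acts trivially on $\mathcal Q$, because $\xi_{g\fc}=\xi_\fc$. For every $f$, the function $(\psi(bQ(u))-1)f$ lies in $\mathcal A$ by Lemma \ref{lem:induction}. Together with Theorem \ref{thm:fourier}, this shows that $SL_2(F_0)$ acts on $\mathcal Q$ and that its upper unipotent subgroup acts trivially. So the whole group acts trivially.

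By Lemmas \ref{lem:support} and \ref{lem:shear}, the operators $\psi(b\langle Au,u\rangle)$ and $\nu_t$ act on $\mathcal Q$. Conjugation by the diagonal torus of $SL_2(F_0)$ makes $b$ and $t$ arbitrarily small without changing this action. Every Schwartz function is fixed by these operators for small $b$ and $t$. So they also act trivially on $\mathcal Q$. By Proposition \ref{prop:dist}, every linear form on $\mathcal Q$ vanishes. Thus $\mathcal A=\cS(W)$.
\end{proof}

\section{Regular Models}
It remains to deduce Theorem \ref{thm:B}. We first write $\Int_\cX(g)$ as a pullback along a section (\S\ref{ss:graph}). Then we use a Cayley transform to obtain classes in the sense of Definition \ref{def:class} (\S\ref{ss:cayley}). To simplify notation, we assume that $\Delta_i$ belongs to a single double coset $Ga_iK$. In general, one sums the description of the generic fiber below over all pairs of cosets.

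\subsection{Description of $\Int_\cX(g)$}\label{ss:graph}
Let $Y\in\cN_c^\sharp(\cX)$ be the universal group and let $N$ be large. Endow $\bY^\sharp\times\bY^\sharp$ with the quasi-polarization $\varpi^{N+c}(\lambda\times-\lambda)$. Let $p_1:\cG\to\cX$ classify the principally polarized $O_F$-modules $X$ of signature $(2,2n)$, framed by this object, such that the inclusion of the first factor lifts to a closed immersion $j:Y\to X$.

A deformation of such an $X$ is given by a direct summand $\Fil_0X$ that lies between $\Fil_0Y$ and the annihilator of $\Fil_1Y$. So $p_1$ is formally smooth of relative dimension $n$. In particular, $\cG$ is regular and flat.

Let $j_2:Y_2\to X$ be the orthogonal complement of $Y$, framed by the second factor. Then $Y\cap Y_2=\ker(\varpi^{N+c}\lambda)$ contains $Y[\varpi^N]$. This defines an isomorphism $\iota:Y[\varpi^N]\to Y_2[\varpi^N]$ with $j=-j_2\iota$. At an $O_C$-point, $TY$ is Lagrangian in $TX$ modulo $\varpi$. So it has a Lagrangian complement in $TX$. Such a complement is the graph of an isometry of Tate lattices that lifts $\iota$. Since $\cX$ is of finite level, we obtain a second map $p_2:\cG\to\cX$. It is $J$-equivariant by flatness.

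For $g\in J^\sharp$, let $\mathcal L_g\subset\bY^\sharp\times\bY^\sharp$ be its graph. The locus where $\mathcal L_g$ defines a direct complement of $Y$ in $X$ is a section $\sigma_g$ of $p_1$: there, $X=Y\times Y^\vee$ with $Y^\vee=\mathcal L_g$. Its conormal bundle is $\Fil_0\mathcal L_g\otimes\Fil_1\mathcal L_g$. In the generic fiber, and hence everywhere, $p_2\sigma_g=g$. Thus
\begin{equation}\label{eq:graph}
\Int_\cX(g)=\chi\big(L\sigma_g^*(p_1^*\cO_{\Delta_1}\otimes^LLp_2^*\cO_{\Delta_2})\big).
\end{equation}
The complex in \eqref{eq:graph} is bounded because $\cX$ is regular. Let $T$ be $p_1^{-1}\Delta_1\cap p_2^{-1}\Delta_2$ modulo nilpotent functions. Over $T$, both $Y$ and $Y_2$ are boundedly isogenous to $Y^\flat\times E$. So there is a constant $c_1$, independent of $N$, such that the quasi-isogeny $h:Y\to Y_2$ defined by the framings becomes a homomorphism after multiplication by $\varpi^{c_1}$. In particular, $T$ is of finite type over $\cM_c$. By d\'evissage, we may replace the complex in \eqref{eq:graph} by a combination $\zeta$ of $J$-equivariant coherent sheaves on $T$.

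The generic fiber of $\cG$ is \'etale over $\bP^{n-1}\times\bP^n\times\bP^n$, where the two conditions that define $T$ are transversal. So $T^\rig$ is \'etale over $\bP^{n-1}$, and $\zeta$ has rank one on it. Let $\Lambda\subset V^\sharp$ be the Tate lattice at $a_1K$, and put $K_N=\{k\in G^\sharp\mid(k-1)\Lambda^\vee\subset\varpi^{N+c}\Lambda\}$. At a point of $T^\rig$ above $a_1K$, the isometries whose graph is a complement of $TY$ form a coset $yK_N$, which determines $TX$. The condition $p_2\in\Delta_2$ means $y\in\Omega$. So, with $G_1=G\cap a_1Ka_1^{-1}$, each fiber of $T^\rig$ over $\bP^{n-1}$ is the subset of
\begin{equation}\label{eq:fiber}
G\times^{G_1}(\Omega/K_N)
\end{equation}
on which the homomorphism $j:Y\to X$ defined by the lattices is a closed immersion.

\subsection{The Cayley transform}\label{ss:cayley}

\begin{lem}\label{lem:tate}
Let $Y,Y'$ be $p$-divisible groups of the same dimension $m$ over $O_C$, or over a complete discrete valuation ring with residue characteristic $p$. For $k>m$, a homomorphism $Y'[p^k]\to Y[p^k]$ that is generically an isomorphism is an isomorphism.
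\end{lem}
\begin{proof}
In characteristic $0$, the two group schemes have the same discriminant \cite[Proposition 2]{Tate}. In characteristic $p$, consider the determinant $a$ of the induced map of contravariant Dieudonn\'e modules modulo $p^k$, over the perfection. Frobenius acts on both top exterior powers by $p^m$ times a unit. So $a^p$ is a unit multiple of $a$ modulo $p$. As $a$ is non-zero modulo $p$, it is a unit.
\end{proof}

Fix distinct elements $\varepsilon_1,\dots,\varepsilon_{2n+3}\in F$ of norm one. For each such $\varepsilon$, consider over $T$ the homomorphism
$$j_\varepsilon=\varpi^{c_1}(j+\varepsilon j_2h):Y\longrightarrow X.$$
On $Y[\varpi^N]$, it equals $j_2\circ(\varepsilon\varpi^{c_1}h-\varpi^{c_1}\iota)$. Consider a closed point. On either eigenspace of the Dieudonn\'e module modulo $\varpi^N$, the determinant of $\varepsilon\varpi^{c_1}h-\varpi^{c_1}\iota$ is a polynomial of degree at most $n+1$ in $\varepsilon$ or $\bar\varepsilon$. Its constant term has valuation $c_1(n+1)$. By Lagrange interpolation, there is a constant $c_2$, independent of $N$, such that at every closed point
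\begin{equation}\label{eq:kernel}
|\ker j_\varepsilon|\leq q^{c_2}
\end{equation}
for some $\varepsilon=\varepsilon_k$. We take $N$ large compared to $c_2$, and put $N'=N-c_2$.

At a point where \eqref{eq:kernel} holds, the image $Y'$ of $j_\varepsilon$ satisfies
\begin{equation}\label{eq:close}
Y'[\varpi^{N'}]=Y[\varpi^{N'}]\quad\text{in }X.
\end{equation}
Condition \eqref{eq:kernel} is open. Suppose that it holds at the generic point of a discrete valuation ring. Then Lemma \ref{lem:tate} shows that the quotient of $Y$ by the closure of the generic kernel is a closed subgroup of $X$. So the kernel has the same order at the special point. Hence \eqref{eq:kernel} defines an open and closed subset of $T$. On it, the kernel has locally constant order, and so it is flat because the rings of $T$ are reduced.

Let $T_k\subset T$ be the open and closed $J$-stable subset where $k$ is the first index with \eqref{eq:kernel}. Along $\sigma_g$, the kernel has order $q^{2c_1(n+1)+2\ord\det(g-\varepsilon)}$. The same formula holds in the generic fiber, with $y$ in place of $g$. So the partition of $T$ corresponds to a partition of the relevant characteristic polynomials into compact open sets $\Sigma_k$.

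Fix $k$ and put $\varepsilon=\varepsilon_k$. Over $T_k$, we have obtained a Lagrangian subgroup $Y'\subset X$, framed by $\mathcal L_\varepsilon\cong\bY^\sharp$, that satisfies \eqref{eq:close}. It is boundedly isogenous to $Y$. The Lagrangian $\mathcal L_{-\varepsilon}$ provides a bounded splitting of $X\to X/Y'=Y'^\vee$. By \eqref{eq:half}, we obtain a $J$-equivariant map
$$\pi_k:T_k\longrightarrow B[\varpi^{N''}],\qquad X\longmapsto(Y',X),$$
for some $N''$. Expressing $\mathcal L_g$ as a graph over $\mathcal L_{-\varepsilon}$ gives the Cayley transform
$$\mathbf c_k(g)=b\,\delta\,(\varepsilon+g)(\varepsilon-g)^{-1},$$
with a constant $b\in F_0^\times$.

\begin{prop}\label{prop:cayley}
The map $\pi_k$ is proper. The class $\xi_k=R\pi_{k*}\zeta$ represents $(1_{\Sigma_k}f)\circ\mathbf c_k^{-1}$. For $g\in J^\sharp_\rs$ with characteristic polynomial in $\Sigma_k$,
$$\Int_\cX(g)=\Int_{\xi_k}(\mathbf c_k(g)).$$
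\end{prop}
\begin{proof}
Over $B[\varpi^{N''}]$, consider the points of $\Delta_1$ such that $Y$ is isogenous to $Y'$ with the given bound, such that $j$ is a homomorphism, and such that $j$ maps $Y[\varpi^{N'}]$ into $Y'$. They form a proper formal scheme over $B[\varpi^{N''}]$. By Lemma \ref{lem:tate}, the condition that $j$ be a closed immersion is open and closed on it. Since $T_k$ is closed in this locus, $\pi_k$ is proper.

Consider an element of \eqref{eq:fiber} whose coset $yK_N$ lies over $\Sigma_k$. The Tate modules of $Y$ and $Y'$ agree modulo $\varpi^{N'}$ in $TX$. So they have the same Lagrangian complements, and $\mathbf c_k(yK_N)$ is the cell defined by $TX$. By Lemma \ref{lem:tate}, $Y\to X$ is a closed immersion if and only if $Y'\to X$ is. So the rank of $\xi_k$ at any torsion point $x$ is the number of elements of \eqref{eq:fiber} over $\Sigma_k$ with cell $\fc(x)$. This number is $\vol(G_1)^{-1}\sum\mu_{\mathbf c_k(yK_N)}(\fc(x))$, summed over the cosets in $\Omega$ that lie over $\Sigma_k$. This proves the second claim.

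By \eqref{eq:close}, $\mathcal L_g$ defines a complement of $Y$ if and only if it defines a complement of $Y'$. So $\sigma_g$ and $\sigma_{\mathbf c_k(g)}$ cut out the same closed subscheme of $T_k$. It is proper by the proof of Proposition \ref{prop:finite}. Both conormal bundles restrict to $\Fil_0\mathcal L_g\otimes\Fil_1\mathcal L_g$ on it. The last claim now follows from \eqref{eq:graph} and Lemma \ref{lem:gysin}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B} and Corollary \ref{cor:parahoric}}\label{ss:parahoric}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $f'_k\in\cS(W')$ be the function that Theorem \ref{thm:A} provides for $\xi_k$. The formula for $\mathbf c_k$ also defines an $H$-equivariant open embedding of $\{\gamma\in S\mid\det(\varepsilon_k-\gamma)\neq0\}$ into $W'$, which preserves matching. It multiplies $\det(e',\gamma e',\dots,\gamma^ne')$ by a constant times $\det(\varepsilon_k-\gamma)^{-n}$. So it changes the transfer factor by a sign $\omega_k(\gamma)$ that only depends on the characteristic polynomial. By Proposition \ref{prop:cayley}, the function
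$$f'=\sum_k\omega_k\,1_{\Sigma_k}\cdot(f_k'\circ\mathbf c_k)$$
has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:parahoric}]
The RZ space for a parahoric subgroup classifies periodic self-dual chains of $O_F$-modules. The isogenies in one period induce maps $t_1,\dots,t_k$ between the line bundles $\Lie_0$. The local model is that of $GL_n$ in the Drinfeld case, so the space is formally smooth over $t_1\cdots t_k=\varpi$; see \cite{RZ,Goertz}. Let $t'_1,\dots,t_l'$ be the same maps for the second factor. Let $\cX$ be the normalized blow-up of the product of the two spaces in the product of the ideals
$$(t_1\cdots t_i,\ t'_1\cdots t'_j),\qquad1\leq i\leq k,\quad1\leq j\leq l.$$
This is the toric modification for the standard triangulation of a product of two simplices. That triangulation is unimodular, so $\cX$ is semi-stable.

We check that $\cX$ is of finite level. A chain is determined by one member $Y$ together with a flag of subgroups of $Y[\varpi]$. This flag can be transported along $\iota$. The resulting chain is self-dual, since this is a closed condition that holds in the generic fiber. So the product of the RZ spaces is of finite level. The above ideals contain $\varpi$, and the $t_j'$ modulo $\varpi$ only depend on $Y[\varpi^2]$ with its flag. So the original and the transported point pull back each ideal to the same invertible ideal. The transported point therefore lifts to $\cX$.
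\end{proof}

\end{document}
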